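# Overhanging solitary gravity waves of unbounded amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional solitary gravity waves on a current of finite depth and constant adverse vorticity. When the vorticity is strong, we prove that the branch bifurcating from the shear flow contains waves of every supercritical speed, overturns, and converges after rescaling to a disk of fluid spinning on the bed. At a fixed large Froude number, the branch bifurcating from the shear flow passes close to a tower of $N$ disks standing on a flat layer, for any prescribed $N$ and any supercritical layer. Finally, overhanging solitary waves of every sufficiently large speed exist for each adverse vorticity, however weak. The proofs combine degree theory with momentum identities, and use neither explicit solutions, gluing, nor computer assistance.

**Contents.** 1. Introduction. 2. Conformal formulation. 3. A priori estimates. 4. Global branches. 5. Overturning. 6. Towers. Appendix A. Quoted results.

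## 1. Introduction

An irrotational solitary gravity wave is a graph of modest slope, and its speed and height are bounded in terms of the depth. Computations dating from the 1980s indicate that vorticity removes all of these restrictions. Teles da Silva and Peregrine [23] and Vanden-Broeck [24, 25] followed solitary waves with constant vorticity away from the shear flow. They saw the profiles overturn, and found families that grow without bound or carry nearly circular bodies of fluid at the crest.

Our starting point is the work of Chen, Varholm, Walsh, and Wheeler [4], who constructed a global curve of solitary gravity waves carrying a point vortex. They observed numerically that these waves overturn. They also showed that Crowdy's explicit zero-gravity family [8] tends to a circle resting on a line. They single out the rigorous construction of a branch joining a shear flow to overhanging waves as a central problem of the subject.

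In this paper we solve that problem for solitary waves with constant vorticity. We also identify the limit of the branch, which is a circle resting on a line even though gravity is present.

### 1.1. The solitary wave problem

Water of undisturbed depth $d_*$ lies over a flat bed, and the gravitational acceleration is $g_*$. In the frame of the wave, the current at infinity is $c_*+\Omega(y-d_*)$ with $c_*,\Omega>0$. This sign of the vorticity is called *adverse*, and it is the sense of rotation of the vortices in [4]. Taking $c_*$ and $c_*/\Omega$ as the units of velocity and length leaves the two parameters
$$d=\frac{\Omega d_*}{c_*},\qquad g=\frac{g_*}{\Omega c_*}.$$

Let $\mathscr D$ be the fluid domain, $\mathscr S$ the free surface, and $\mathscr B=\{y=0\}$ the bed. The velocity is $(\psi_y,-\psi_x)$, where
$$
\begin{aligned}
\Delta\psi&=1 &&\text{in }\mathscr D,\\
\psi&=-m &&\text{on }\mathscr B,\qquad m:=d-d^2/2,\\
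\psi=0,\quad |\nabla\psi|^2+2g(y-d)&=1 &&\text{on }\mathscr S.
\end{aligned}\tag{1.1}
$$
As $|x|\to\infty$, the surface approaches $\{y=d\}$ and $\nabla\psi\to(0,U(y))$, where $U(y):=1+y-d$.

By a *wave* we mean a solution that is symmetric about $\{x=0\}$, has no stagnation point on $\mathscr S$, and whose surface descends strictly on each side of the crest. The surface need not be a graph. Section 2.1 gives the precise definition and the topology.

The flow is *supercritical* when $\varepsilon:=1-d-gd$ is positive, and *critical* when $\varepsilon=0$. We hold fixed one of the quantities
$$\Lambda:=\frac gd=\frac{g_*}{\Omega^2d_*},\qquad F:=\frac1{\sqrt{gd}}=\frac{c_*}{\sqrt{g_*d_*}}.$$
Fixing $\Lambda$ means fixing gravity, depth and vorticity while the speed varies. Fixing the Froude number $F$ means varying the vorticity instead.

Each of these curves in the $(d,g)$-plane has exactly one critical point. Adjoin the shear flow at that point to the set of all waves over the curve, and take its connected component. We denote the result by $\mathscr C_\Lambda$ in the first case and $\mathscr K_F$ in the second.

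The limiting shapes are the *towers*
$$\mathscr T(N,d):=\{y=d\}\cup\bigcup_{j=1}^N\partial B_2\big(i(d+4j-2)\big).$$
The radius $2$ is that of a rigidly rotating disk with unit vorticity and unit speed at its rim. Convergence of surfaces always refers to the Hausdorff distance. A wave whose surface is close to $\mathscr T(N,d)$ overhangs at least $N$ times on each side.

### 1.2. Statement of results

Our first theorem concerns the branch with fixed physical data.

**Theorem 1.1** (Unbounded branches). *There exists $\Lambda_0>0$ such that the following hold for $0<\Lambda<\Lambda_0$.*

(a) (All speeds) *$\mathscr C_\Lambda$ contains a wave of every supercritical speed $c_*$.*

(b) (No singularities) *The part of $\mathscr C_\Lambda$ on which $c_*$ does not exceed a given value is compact.*

(c) (Limiting behavior) *Along every sequence in $\mathscr C_\Lambda$ with $c_*\to\infty$, the surfaces converge to $\mathscr T(1,0)$. In particular, all sufficiently fast waves on $\mathscr C_\Lambda$ overhang, and their dimensional amplitude is $(4+o(1))c_*/\Omega$.*

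At fixed Froude number, the branch goes on to visit much more singular configurations.

**Theorem 1.2** (Towers). *Let $N\ge1$ and $d_0\in(0,1)$. For every sufficiently large $F$, the branch $\mathscr K_F$ contains a wave with $d=d_0$, chosen so that the surfaces converge to $\mathscr T(N,d_0)$ as $F\to\infty$.*

The last result puts no restriction on the size of $g_*$, $d_*$ or $\Omega$.

**Theorem 1.3** (Arbitrary adverse vorticity). *Let $\Lambda>0$. For every sufficiently large $F$, the branch $\mathscr K_F$ contains a wave with $g/d=\Lambda$, chosen so that the surfaces converge to $\mathscr T(1,0)$ as $F\to\infty$.*

Thus for no adverse constant vorticity is there an upper bound on the speed or the amplitude of solitary waves.

Two earlier works are especially close to ours. Haziot and Wheeler [13] constructed global curves of solutions to (1.1) at fixed $d$. Their formulation permits overhanging, but they leave open whether it occurs; see [6] for general vorticity. Dávila, del Pino, Musso, and Wheeler [9] glued a disk to a strip through a thin neck, and so obtained overhanging solitary waves near $\mathscr T(1,d)$ for small $g$. That construction is local and does not connect the waves to a shear flow. Theorem 1.2 gives a new existence proof for waves of this shape, provides the connection, and allows any number of disks. Chains of disks have also been computed for periodic waves [10].

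For periodic waves with constant vorticity, global bifurcation allowing overhangs goes back to Constantin, Strauss, and Vărvărucă [7]. Overhanging periodic waves were obtained by perturbing explicit zero-gravity solutions in [14, 12]. Cadiot and Haziot [3] recently gave a computer-assisted proof of overturning along a periodic branch. Overturning of internal fronts is treated in [5]. None of these arguments applies to the solitary problem (1.1).

Our thresholds for $\Lambda$ and $F$ come from compactness and are not explicit. We do not recover the fine description of the neck given in [9], and we do not decide whether the curves at fixed $d$ in [13] overturn.

### 1.3. Outline of the proof and plan of the article

The vertical momentum flux through a horizontal section of a wave equals the weight of the fluid above it. Hence no neck can close while $g>0$, which leads to compactness. Conversely, the pressure in a narrow neck is almost nonnegative, so the neck pushes upward with a force comparable to its width. A narrow neck must therefore have width $O(g)$. Because intermediate widths are excluded, the number of disks stacked on the wave is locally constant as long as $g/d$ is small. This number starts at zero, which gives Theorem 1.1.

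At fixed $F$ we show that the amplitude becomes large, so the number of disks has to change. It can do so only when $d$ is small, and only by one at a time. Tracking these changes gives Theorems 1.2 and 1.3.

Several tools are borrowed:

- The conformal setting and the nodal analysis follow [4, 13].
- The second identity in Lemma 2.3 is a holomorphic form of the flow force flux function of [16], and is related to the formulation in [7].
- Identity (2.6) appears in [13] and descends from [22, 18].
- Disks are recognized by Weinberger's proof [26] of Serrin's theorem [20]. For degeneration to tangent balls in that problem, see [1].
- The relation between neck size and force is familiar for surfaces of constant mean curvature [15], and necks of size comparable to $g$ occur in [9].

Sections 2 and 3 contain the identities and estimates, and Section 4 the continuation argument. Theorem 1.1 is proved in Section 5, and the other two theorems in Section 6.

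### 1.4. Notation

We write $z=x+iy$ and $\zeta=\xi+i\eta$, and set $\Pi:=\{|\eta|<1\}$, $\Pi_+:=\{0<\eta<1\}$ and $\Gamma:=\{\eta=1\}$. Fix $\alpha\in(0,1)$. Let $\mathscr X$ and $\mathscr Y$ consist of the even functions in $C^{3+\alpha}(\mathbb R)$ and $C^{2+\alpha}(\mathbb R)$, respectively, that vanish at infinity together with their derivatives. Constants $C$ are absolute, while $C_M$ depends only on $M$. Integrals without limits are over $\mathbb R$. We pass to subsequences without relabeling.

## 2. Conformal formulation

### 2.1. Abstract operator equation

For bounded $\varphi\colon\mathbb R\to\mathbb R$, put
$$\mathcal E\varphi(\zeta):=\frac\pi4\int\varphi(s)\operatorname{sech}^2\frac{\pi(\zeta-s)}2\,ds,\qquad\zeta\in\Pi .$$
This is the derivative of a holomorphic function that is real on $\mathbb R$ and whose imaginary part is bounded, with trace $\varphi$ on $\Gamma$. In particular, $\mathcal E$ is injective and $\mathcal E1=1$. For smooth $\varphi$, the trace of $\mathcal E\varphi$ on $\Gamma$ is $G\varphi+i\varphi'$, where
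$$G\varphi(\xi)=\varphi(\xi)+\frac\pi4\,\mathrm{p.v.}\!\int\frac{\varphi(\xi)-\varphi(\xi+s)}{\sinh^2(\pi s/2)}\,ds$$
is the Dirichlet–Neumann operator of $\Pi_+$.

Given $w\in\mathscr X$, define $f=x+iy$ by $f(0)=0$ and $f_\zeta=d+\mathcal Ew$, so that $y=d+w$ on $\Gamma$. Set
$$\varphi_1(w):=w+\tfrac12w^2,\qquad\varphi_2(w):=(1+g)w^2+\tfrac13w^3,$$
$$\mathcal Q:=wGw-\tfrac12G(w^2)=\frac{w^2}2+\frac\pi8\int\frac{(w(\xi+s)-w(\xi))^2}{\sinh^2(\pi s/2)}\,ds\ge0.\tag{2.1}$$

Let $\phi$ be the bounded harmonic function on $\Pi_+$ equal to $\varphi_1(w)$ on $\Gamma$ and to $0$ on $\mathbb R$. The stream function will be $\psi=\varphi_1(y-d)-\phi$. It has the required boundary values, and on $\Gamma$
$$\psi_\eta=b:=d(1+w)+\mathcal Q.$$
The Bernoulli condition is therefore
$$\mathscr F(w,d,g):=b^2-(1-2gw)|f_\zeta|^2=0\quad\text{on }\Gamma.\tag{2.2}$$
The map $\mathscr F\colon\mathscr X\times\mathbb R^2\to\mathscr Y$ is real analytic.

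**Definition 2.1.** A *wave* is a solution of (2.2) with $0<d<1$, $g>0$, $2gw(0)<1$, and $w'<0$ on $(0,\infty)$. Its amplitude is $a:=w(0)$ and its height is $H:=d+a$. Waves carry the topology of $\mathscr X\times\mathbb R^2$.

**Lemma 2.2** (Physical solutions). *For a wave, $f$ is injective on $\overline\Pi$ and $|f_\zeta|\ge d$. In $\overline{\Pi_+}\cap\{\xi\ge0\}$ we have $x_\eta\ge0$ and $x\ge d\xi$. The function $\psi$ solves (1.1) in $\mathscr D=f(\Pi_+)$. Moreover, $\psi<0$ in $\mathscr D$, and $\psi_x>0$ in $(\mathscr D\cup\mathscr S)\cap\{x>0\}$.*

*Proof.* The maximum principle gives $x_\eta=-y_\xi\ge0$ in the right half of $\Pi_+$. On $\mathbb R$ we have $x_\xi\ge d$, so $x\ge d\xi$. Since $w$ is strictly decreasing for $\xi>0$, the map $f$ is injective on $\partial\Pi$, and hence on $\overline\Pi$ by the argument principle.

On $\Gamma$ we have $|f_\zeta|\ge b\ge d$, and this bound extends to $\Pi$ by the maximum principle. The signs of $\psi$ and $\psi_x$ follow from the same principle, since $\psi_x=-bw'/|f_\zeta|^2$ on $\Gamma$. ∎

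### 2.2. Holomorphic and integral identities

The functions
$$Z:=U(y)-\psi_y-i\psi_x,\qquad V:=1-d-Z=\psi_y-y+i\psi_x$$
are holomorphic, and real on the bed. We extend them by reflection and regard them as functions of either $z$ or $\zeta$. By the Hopf lemma for $\psi_x$, the function $V$ increases along the right half of the bed, with limit $1-d$.

**Lemma 2.3.** *Every wave satisfies*
$$Zf_\zeta=\mathcal E\varphi_1(w),\qquad Z^2f_\zeta=\mathcal E\varphi_2(w),\tag{2.3}$$
*and consequently*
$$(\mathcal E\varphi_1(w))^2=(d+\mathcal Ew)\,\mathcal E\varphi_2(w).\tag{2.4}$$

*Proof.* The first identity is the definition of $\phi$. Along $\mathscr S$ the form $(\psi_y+i\psi_x)\,dz$ is real, so
$$\operatorname{Im}(Z^2dz)=(U^2-|\nabla\psi|^2)\,dy=d\varphi_2(w).$$
Consider a primitive of $Z^2f_\zeta$ that is real on $\mathbb R$. Its imaginary part tends to zero at infinity, because $Z$ does. It therefore equals $\varphi_2(w)$ on $\Gamma$. ∎

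**Lemma 2.4** (Total momentum). *Every wave has $\varepsilon>0$ and $w\in L^1$. The excess area $A:=\int w(d+Gw)$ satisfies $A\ge\int wGw\ge\int\mathcal Q$, and*
$$\int\big((1-d)^2-V^2\big)f_\zeta\,d\xi=2gA,\tag{2.5}$$
$$2\varepsilon\int w=2g\int wGw+\int\Big((d+g)w^2+\tfrac13w^3\Big).\tag{2.6}$$

*Proof.* The pressure $p:=\frac12(1-|\nabla\psi|^2)+\psi-g(y-d)$ vanishes on $\mathscr S$. The tensor
$$T:=\begin{pmatrix}p+\psi_y^2&-\psi_x\psi_y\\-\psi_x\psi_y&p+\psi_x^2\end{pmatrix}$$
has divergence $(0,-g)$ and zero normal component on $\mathscr S$. On the bed, $2(p-gd)=(1-d)^2-V^2$.

Integrating the second row over $f([-R,R]\times[0,1])$ gives (2.5) with both integrals restricted to $[-R,R]$, up to an error $o(1)$ as $R\to\infty$. For $\varphi\in\mathscr X$, the integrals of $\mathcal E\varphi$, $G\varphi$ and $\varphi$ over $[-R,R]$ differ by $o(1)$. By (2.3), the integrand in (2.5) is $2(1-d)\mathcal E\varphi_1(w)-\mathcal E\varphi_2(w)$. Thus (2.6) also holds in this truncated sense.

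By (2.1), $\int_{-R}^RwGw\ge\int_{-R}^R\mathcal Q-o(1)$, so $\varepsilon>0$. The integrands on the right of (2.6) are $o(w)$ at infinity. Hence $w\in L^1$, and we may let $R\to\infty$. ∎

## 3. A priori estimates

Let $\mathscr W$ be the set of waves satisfying
$$8ga\le1,\qquad16gd\le1,$$
and let $\mathscr W_M$ be its subset on which $a\le M$. On the surface of a wave in $\mathscr W$ we have $\frac34\le|\nabla\psi|^2\le1$.

### 3.1. Pointwise bounds

**Lemma 3.1.** *Every wave in $\mathscr W$ has $g\le\frac12$. If $d\le\frac18$, then $a\ge1$.*

*Proof.* The quotient $\varphi_1(w)/(d+w)$ increases with $w$. Therefore $\phi\le y\,\varphi_1(a)/H$ in $\mathscr D$, with equality at the crest. Comparing vertical derivatives there gives
$$1-2ga\le\sqrt{1-2ga}\le1+a-\frac{\varphi_1(a)}H=1-\frac aH\Big(1-d-\frac a2\Big).$$
Thus $1-d-a/2\le2gH\le\frac38$. If $d\le\frac18$, then $a\ge1$ and $g\le\frac18$. Otherwise $g\le1/(16d)\le\frac12$. ∎

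**Lemma 3.2** (Velocity bounds). *For a wave in $\mathscr W$, the domain $\mathscr D$ contains no disk of radius greater than $2$, and*
$$|\psi|+|\nabla\psi|\le C,\qquad|\nabla\psi(z)|\le1+C\operatorname{dist}(z,\mathscr S)^{1/3}.\tag{3.1}$$

*Proof.* Slide a disk $B_r(z_0)\subset\mathscr D$ upward until it touches $\mathscr S$. In this disk $\psi\le(|z-z_0|^2-r^2)/4$, so $r/2\le|\nabla\psi|\le1$ at the point of contact.

Every $z_0\in\mathscr D$ is thus within distance $2$ of $\partial\mathscr D$. By Theorem A.3(i), there is an absolute $r$ such that $\partial B_r(z_0)$ has harmonic measure at most $\frac12$ at $z_0$, relative to $\mathscr D\cap B_r(z_0)$. Since $|\psi|+|z-z_0|^2/4$ is harmonic,
$$|\psi(z_0)|\le m+r^2/4+\tfrac12\sup|\psi|.$$
This bounds $\psi$. In $\mathscr D\cap\{y<1\}$ we have the barrier $|\psi|\le m+Cy-y^2/2$, so $-C\le\psi_y\le1$ on the bed. As $|\nabla\psi|^2$ is subharmonic, $|\nabla\psi|\le C$ everywhere.

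Finally, let $\varrho:=\operatorname{dist}(z_0,\mathscr S)<1$ and $r:=\varrho^{1/3}$. Consider the holomorphic function $V+\operatorname{Im}z_0$ on $f(\Pi)\cap B_r(z_0)$. Its modulus is at most $C$, and at most $1+r$ on $\partial f(\Pi)$. Theorem A.3(i) gives $|\nabla\psi(z_0)|\le1+r+C(\varrho/r)^{1/2}$. ∎

### 3.2. Momentum balance above a section

For $d<t\le H$, the section $\mathscr D\cap\{y=t\}$ is an interval $|x|<X(t)$. We put $X=\infty$ for $t\le d$ and $X=0$ for $t>H$. Let $\mathscr D_t:=\mathscr D\cap\{y>t\}$, and let $L(t)$ be the length of $\mathscr S\cap\{y>t\}$. The function
$$P:=\psi-2p=|\nabla\psi|^2-\psi-1+2g(y-d)$$
is bounded by $C$, vanishes on $\mathscr S$, and satisfies $\Delta P=2|D^2\psi|^2-1\ge0$.

**Lemma 3.3** (Caps). *For a wave in $\mathscr W$ and $d<t\le H$, writing $X=X(t)$, we have*
$$\int_{-X}^X(p+\psi_x^2)(x,t)\,dx=g|\mathscr D_t|,\tag{3.2}$$
$$\int_{\mathscr D_t}P=-g\int_{\mathscr D_t}(y-t)+O(X+X^2),\tag{3.3}$$
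$$|\mathscr D_t|+L(t)\le C(H-t+X+X^2),\tag{3.4}$$
$$2(H-t)\le L(t)\le CX/g.\tag{3.5}$$

*Proof.* Integrating the second row of $\operatorname{div}T$ over $\mathscr D_t$ gives (3.2). Put $I:=\int_{\mathscr D_t}(y-t)$. Multiply the first row by $x$, the second row by $y-t$, and the equation $\Delta\psi=1$ by $\psi$. Integration by parts gives
$$\int_{\mathscr D_t}(p+\psi_y^2)=O(X^2),\qquad\int_{\mathscr D_t}(p+\psi_x^2)=gI,\qquad\int_{\mathscr D_t}(|\nabla\psi|^2+\psi)=O(X).$$
These imply (3.3). They also imply
$$\tfrac34|\mathscr D_t|\le\int_{\mathscr D_t}\big(1-2g(y-d)\big)=4\int_{\mathscr D_t}\psi_x^2-gI+O(X+X^2).$$
Because $\psi_x$ is bounded and has the sign of $x$,
$$\int_{\mathscr D_t}\psi_x^2\le C\int_t^H|\psi(0,y)|\,dy\le C(H-t).$$
Integrating $\Delta\psi=1$ gives $L(t)\le C(|\mathscr D_t|+X)$, so (3.4) follows. Combining the last inequality with (3.2) gives (3.5). ∎

**Lemma 3.4** (Short chords). *On $\mathscr W_M$, the length of $f([-R,R]+i)$ is bounded in terms of $M$ and $R$. For $\xi_0\in\mathbb R$ and $0<r<\frac12$, there is $r'\in(r,\sqrt r)$ such that*
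$$|f(\xi_0+r'+i)-f(\xi_0-r'+i)|\le C_{M,\xi_0}|\log r|^{-1/2}.$$

*Proof.* We have $x_\eta=-y_\xi$, while $0\le y\le1+M$ in $\Pi_+$ and $x_\xi\le1+M$ on $\mathbb R$. Hence
$$\int_R^{R+1}x(\xi,1)\,d\xi\le(R+2)(1+M).$$
Applying (3.4) at a point where the integrand does not exceed its mean gives the length bound. Since $|x(\xi,\eta)|\le|x(\xi,1)|$, the area of $f([-R,R]\times[0,1])$ is bounded as well. Theorem A.3(ii) now applies. ∎

### 3.3. Decay

**Lemma 3.5** (Uniform decay). *As $\xi\to\infty$, we have $w(\xi)\to0$ uniformly on $\mathscr W_M$.*

*Proof.* Suppose not. By monotonicity, there are waves in $\mathscr W_M$ with translates $w_n$ that converge locally uniformly to a constant $\tau>0$. Let $d_n\to d\ge0$ and $g_n\to g$. By (2.4), the function $\varphi_1(t)^2/(d+t)-\varphi_2(t)$ vanishes at $t=\tau$. It also tends to $0$ as $t\to0$. Its derivative is $1-Q(t)$, where
$$Q(t):=u(t)^2+2gt,\qquad u(t):=1+t-\frac{\varphi_1(t)}{d+t}=\frac m{d+t}+\frac{d+t}2.$$
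Thus $Q$ has mean $1$ on $[0,\tau]$. It is strictly convex with $Q(0+)\le1$, so $Q(\tau)>1$.

On the other hand, the translated functions $1+\tau-Z_n$ are uniformly bounded on $\Pi$ and converge to $u(\tau)$. On $\partial\Pi$ their moduli are at most $\sqrt{1-2g_nw_n}+|w_n-\tau|$. The Poisson formula gives $u(\tau)^2\le1-2g\tau$, a contradiction. ∎

**Lemma 3.6** (Tails). *On $\mathscr W_M$ we have $A\le C_M(1+\int w)$. If $d$ is sufficiently small, depending on $M$, then $w\le C_Me^{-|\xi|/2}$.*

*Proof.* Use Lemma 3.5 to choose $\xi_0$ with $w(\xi_0)\le\frac14$. On $\Gamma$ we have $|f_\zeta|\le2b$. Lemmas 2.4 and 3.4 then give
$$A\le\int_\Gamma w|f_\zeta|\le C_M+C\int w+\tfrac12\int\mathcal Q\le C_M+C\int w+\tfrac12A.$$

For the second claim, let $\Theta(t):=t^2/(d+t)$, which is increasing. Monotonicity gives $w(\xi)\le C\mathcal Ew(\xi)$ for $\xi\ge1$. Hence, by (2.4),
$$\Theta(w(\xi))\le C\,\mathcal E\varphi_2(w)(\xi),\qquad\xi\ge1.$$
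Given $\theta\in(0,1)$, take $d$ small and $\xi_0\ge1$ large enough that $d+w\le\theta$ for $|\xi|\ge\xi_0$. There $\varphi_2(w)\le C\theta\,\Theta(w)$.

The kernel of $\mathcal E$ is $O(e^{-\pi|\xi|})$ on $\mathbb R$. Therefore $S:=\sup_{\xi\ge\xi_0}\Theta(w)\min(e^\xi,K)$ satisfies $S\le C_{M,\theta}+C\theta S$, uniformly in $K\ge1$. Fix $\theta$ small and let $K\to\infty$. ∎

## 4. Global branches

### 4.1. Monotonicity

Both $\psi$ and $\frac12|\nabla\psi|^2+gy$ are constant on $\mathscr S$. Thus $\nabla(\frac12|\nabla\psi|^2+gy)=\lambda\nabla\psi$ there, for a scalar function $\lambda$. The first component of this relation says that the harmonic function $\rho:=\psi_x=-\operatorname{Im}Z$ satisfies
$$\rho_\eta=\sigma\rho\quad\text{on }\Gamma,\qquad\sigma:=\frac{\lambda|f_\zeta|}{|\nabla\psi|}\to d(1+g)\quad\text{as }|\xi|\to\infty.\tag{4.1}$$
The computation is local, so it applies to any solution of (2.2) with $b>0$ and $f_\zeta\ne0$.

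**Lemma 4.1** (Open property). *Every solution of (2.2) that is sufficiently close to a wave in $\mathscr X\times\mathbb R^2$ is a wave.*

*Proof.* The given wave has $w''(0)<0$. Otherwise, (4.1) and the oddness of $\rho$ in $\xi$ would make all first and second derivatives of $\rho$ vanish at $\zeta=i$, contrary to Serrin's corner lemma [20].

We can therefore find $R,\theta>0$ such that every nearby solution has $w'<0$ on $(0,R]$ and $\sigma<1/(1+\theta)$ on $[R,\infty)$. For such a solution, a negative infimum of $\rho/(\eta+\theta)$ over the right half of $\Pi_+$ would be attained on $\Gamma\cap\{\xi>R\}$. At that point $\sigma\rho=\rho_\eta\le\rho/(1+\theta)$, which is impossible. Hence $\rho\ge0$. The Hopf lemma and (4.1) give $\rho>0$, and so $w'<0$, on $\Gamma\cap\{\xi>0\}$. ∎

### 4.2. Compactness and Fredholmness

**Lemma 4.2** (Compactness). *Consider a sequence in $\mathscr W$ with $(d_n,g_n)\to(d,g)$, where $d,g>0$. If $(d,g)$ is supercritical, a subsequence converges to a wave. If $(d,g)$ is critical, then $w_n\to0$ in $\mathscr X$.*

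*Proof.* The amplitudes are bounded, since $8g_na_n\le1$. Lemma 3.4 and monotonicity show that $\{w_n\}$ is equicontinuous at each $\xi_0\ne0$. At $\xi_0=0$ the same lemma produces a section with $X$ small, and then (3.5) gives equicontinuity. By Lemma 3.5, the $w_n$ have a common modulus of continuity $\omega$ on $\mathbb R$.

Let $K_n:=\|w_n'\|_\infty$. Splitting the integral in (2.1) at $|s|=r<1$, we find
$$K_n\le2\|b_n\|_\infty\le C'\big(r^{-1}+\omega(r)K_n\big),$$
with $C'$ independent of $n$ and $r$. So $K_n$ is bounded.

Suppose now that $w_n$ is bounded in $C^\ell$, where $\ell\ge1$. The quotients $(w_n(\cdot+s)-w_n)/s$ are $O(1)$ in $C^{\ell-1}$ and $O(1/|s|)$ in $C^\ell$. By interpolation, they and their squares are $O(|s|^{-\theta})$ in $C^{\ell-1+\theta}$ for $0<\theta<1$. Hence $b_n$, and with it $\log|\partial_\zeta f_n|$, is bounded in $C^{\ell-1+\theta}(\Gamma)$. If $\ell+\theta\notin\mathbb N$, Privalov's theorem gives the same bound for the conjugate function, so $w_n$ is bounded in $C^{\ell+\theta}$. By iteration, all derivatives of $w_n$ are uniformly bounded. Together with Lemma 3.5, this gives a limit $w$ in $\mathscr X$.

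The limit solves (2.2) and has $|f_\zeta|\ge d$, with $\rho\ge0$ for $\xi>0$. By (4.1) and the Hopf lemma, it is either zero or a wave. Lemma 2.4 excludes a wave in the critical case. In the supercritical case, $\mathscr F_w(0,d,g)=-2d\,(G-d(1+g))$ is invertible by Theorem A.1(i), so the implicit function theorem excludes $w=0$. ∎

**Lemma 4.3** (Fredholmness). *At every wave in $\mathscr W$, the operator $\mathscr F_w$ is Fredholm of index zero.*

*Proof.* Let $\mathcal R\varphi:=\operatorname{Re}\big((d/f_\zeta)\,\mathcal E\varphi\big)|_\Gamma$. This is an isomorphism $\mathscr X\to\mathscr Y$, because $G$ is one, and because multiplication by $d/f_\zeta$ is invertible on the space $\mathcal E\mathscr X$ of holomorphic functions.

By the preceding proof, $w$ is smooth and all its derivatives vanish at infinity. Consequently $(\mathcal R-G)G^{-1}$ and $\varphi\mapsto wG\varphi-G(w\varphi)$ are compact from $\mathscr X$ to $\mathscr Y$: each takes bounded sets to uniformly decaying bounded subsets of $C^3$. Modulo compact operators, we therefore have
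$$-\frac d{2b^2}\mathscr F_w\equiv\mathcal R-d(1+g)\equiv\mathcal RG^{-1}\big(G-d(1+g)\big).$$
The last operator is invertible. ∎

### 4.3. Continuation

**Proposition 4.4.** *Let $t\mapsto(d(t),g(t))$, $0\le t\le1$, be an analytic arc in $\{d,g>0,\ 16gd<1\}$ that is critical at $t=0$ and supercritical for $t>0$. Let $M>0$. There is a path-connected set of waves in $\mathscr W_M$ over this arc which has the critical shear flow in its closure and contains a wave with*
$$t=1,\quad\text{or}\quad a=M,\quad\text{or}\quad8ga=1.\tag{4.2}$$

*Proof.* By Lemma 4.2, all waves in $\mathscr W$ with parameters near $(d(0),g(0))$ are small in $\mathscr X$. By Lemmas 4.1–4.3 and Theorem A.2, their degree modulo $2$ is constant on the supercritical part of a small disk about this point. Evaluating it on the line $d=d(0)$ with Theorem A.1(ii), we see that it equals $1$.

Let $K$ consist of $(0,0)$ and the pairs $(w,t)$ that represent waves in $\mathscr W_M$. This set is compact. Suppose that the component of $(0,0)$ contains no point satisfying (4.2). Then $(0,0)$ lies in a closed and open subset $K_0\subset K$ that contains no such point. By Lemma 4.1, $K_0\cap\{t>0\}$ is open in the zero set of $\mathscr F$ over the arc. Its slices have degree $1$ for small $t$, and the slice at $t=1$ is empty. This contradicts Theorem A.2.

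By the boundary bumping lemma for continua, some component of $K\setminus\{(0,0)\}$ contains a point satisfying (4.2) and has $(0,0)$ in its closure. A Lyapunov–Schmidt reduction shows that $K\setminus\{(0,0)\}$ is locally homeomorphic to a finite-dimensional semianalytic set; see [2]. Such sets are locally path connected [17], so this component is path connected. ∎

## 5. Overturning

### 5.1. Chains of disks

We use the following observation from [26]. Suppose that $\Delta\psi=1$ and $|\nabla\psi|^2-\psi-1=0$ on a connected open set. Then $2|D^2\psi|^2=1$, which forces $D^2\psi=\frac12I$. Hence
$$\psi=\tfrac14|z-z_0|^2-1\quad\text{for some }z_0.\tag{5.1}$$

**Lemma 5.1** (Quantization). *Consider a sequence in $\mathscr W_M$ with $g_n\to0$, and heights $t_n\le H_n$ with $t_n\to t$ and $X_n(t_n)\to0$. Along a subsequence, and for some integer $k\ge0$,*
$$\mathscr S_n\cap\{y\ge t_n\}\to\{it\}\cup\bigcup_{j=1}^k\partial B_2\big(i(t+4j-2)\big).$$
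*If in addition $t_n-d_n\to0$, then $\mathscr S_n\to\mathscr T(k,t)$.*

*Proof.* Let $D_n$ be the part of the fluid above $t_n$. These sets are uniformly bounded by (3.4). The maximum principle bounds $P_n(z)$ by a constant times the angle that the section subtends at $z$. So $\int_{D_n}P_n^+\to0$, and then (3.3) gives $\int_{D_n}|P_n|\to0$.

The functions $\psi_n1_{D_n}$ converge uniformly to a Lipschitz function $\psi\le0$. This limit is supported in $\{y\ge t\}$, is even in $x$, and is nondecreasing in $x>0$. On $\{\psi<0\}$ the convergence is locally smooth, so (5.1) holds on each component. The components are therefore disks of radius $2$ centered on the imaginary axis.

Let $\Sigma$ be a Hausdorff limit of the arcs $\mathscr S_n\cap\{y\ge t_n\}$. It is connected and contains $it$. It also contains the boundaries of the disks, because $\psi$ is not smooth across them.

Suppose that $z_0$ is any other point of $\Sigma$. For small $r$, take a smooth $\chi$ with $1_{B_r(z_0)}\le\chi\le1_{B_{2r}(z_0)}$. The arcs have length at least $r-o(1)$ in $B_r(z_0)$. Hence
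$$o(1)=\int_{D_n}\psi_n\Delta\chi=\int_{D_n}\chi-\int_{\partial D_n}\chi|\nabla\psi_n|\le4\pi r^2-\tfrac12r+o(1),$$
which is false for small $r$. Since $\Sigma$ is connected, the circles form a chain starting at $it$.

For the last claim, note that the rest of $\mathscr S_n$ lies between the heights $d_n$ and $t_n$, and runs from $x=\pm X_n(t_n)$ to $\pm\infty$. ∎

Next we show that a wave on a very thin layer cannot meet the bed along a segment. The pressure on such a segment would be negative, so it could not support the fluid.

**Lemma 5.2** (Vanishing depth). *Every sequence in $\mathscr W_M$ with $d_n\to0$ has $g_n\to0$, and has a subsequence with $\mathscr S_n\to\mathscr T(\nu,0)$ for some integer $\nu\ge1$.*

*Proof.* Let $g_n\to g$ and, by Helly's theorem, $w_n\to w$ pointwise. We claim that $w=0$ on $(0,\infty)$. If not, then (2.3) gives
$$V_n\to V:=-\frac{\mathcal E(w^2/2)}{\mathcal Ew}<0\qquad\text{locally uniformly on }\mathbb R.$$

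For large $\xi_0$, let $R:=[\xi_0/2,3\xi_0/2]\times[-1,1]$. Let $\omega$ be harmonic measure on $\partial R$ at $\xi_0$, and $\varpi$ the measure of the vertical sides. Since $\operatorname{Im}V_n$ has the sign of $\eta$ on $R$, the function $Y:=V_n(\xi_0)/V_n$ satisfies $|\arg Y|<\pi$ for large $n$. Therefore
$$\int_{\partial R}|Y|^{1/4}\,d\omega\le\sqrt2\operatorname{Re}Y^{1/4}(\xi_0)=\sqrt2,$$
and so $\log^+|Y|$ is bounded in $L^2(\omega)$. On the horizontal sides, $|V_n|\ge1-d_n-2w_n(\xi_0/2)$. It follows that
$$0=\int_{\partial R}\log|Y|\,d\omega\le(1-\varpi)\log\frac{|V_n(\xi_0)|}{1-d_n-2w_n(\xi_0/2)}+C\sqrt\varpi.$$
Let $n\to\infty$ and then $\xi_0\to\infty$, using Lemma 3.5. Since $V$ is even and is nondecreasing on $(0,\infty)$, we conclude that $V\le-1$ on $\mathbb R$.

The exponential bound in Lemma 3.6 allows us to pass to the limit in (2.5), which gives $\int(1-V^2)\,\mathcal Ew\ge0$. Hence $V\equiv-1$. By (2.3) and the injectivity of $\mathcal E$, we have $\varphi_1(w)=2w$ and $\varphi_2(w)=4w$ almost everywhere. Wherever $w\ne0$, these equations force $w=2$ and $g=\frac13$. This contradicts $8g_na_n\le1$, and the claim follows.

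In particular, $\partial_\zeta f_n(0)\to0$. The Schwarz lemma for $f_n^{-1}$ gives $\operatorname{dist}(0,\mathscr S_n)\to0$, so there are $t_n\to0$ with $X_n(t_n)\to0$. By Lemma 3.1, $a_n\ge1$, and thus (3.5) implies $g_n\to0$. Now apply Lemma 5.1. ∎

### 5.2. Necks

**Lemma 5.3** (No intermediate necks). *There is an absolute constant $r_0\in(0,\frac1{10}]$ with the following property. Consider a wave in $\mathscr W_M$ with $g$ sufficiently small, depending on $M$. If $t\le H$ and $X(t)\le r\le\min(r_0,t)$, then there is $t'\le H$ such that*
$$|t'-t|\le r,\qquad X(t')\le C_Mg.$$

*Proof.* Assume first that $X>r/2$ on $[t-r/2,t+r/2]$, so that $B_{r/2}(it)\subset\mathscr D$. On the section at height $t$, (3.1) gives $p\ge-Cr^{1/3}-gM$. Let $\theta$ be a small absolute constant, and distinguish two cases.

If $|\psi(it)|\ge\theta r$, then $\int_0^{X(t)}\psi_x^2\,dx\ge\theta^2r$ by the Cauchy–Schwarz inequality.

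If $|\psi(it)|<\theta r$, apply Harnack's inequality to the positive harmonic function $|z-it|^2/4-\psi$. This gives $|\nabla\psi|\le C(\theta+r)\le\frac12$ on $B_{r/4}(it)$, and hence $p\ge\frac14$ there.

In either case, (3.2) yields $g|\mathscr D_t|\ge r/C$ once $r_0$ and $gM$ are small. By (3.4), $r\le C_Mg$.

Consequently, whenever $r>C_Mg$, there is $t_1\le H$ with $|t_1-t|\le r/2$ and $X(t_1)\le r/2\le t_1$. Iterate until $r\le C_Mg$. ∎

**Lemma 5.4** (Tall waves have necks). *For each $h>0$ there is $M=M(h)>h$ such that every wave in $\mathscr W$ with $a=M$ and $g$ sufficiently small has $X(t)\le r_0$ for some $t\in[1,H-h]$.*

*Proof.* Consider functions $\psi\le0$ on a rectangle of width $2r_0$ and height $5$, with $\Delta\psi=1$ and $|\psi|+|\nabla\psi|\le C$. None has the form (5.1). By compactness, the integral of $\big||\nabla\psi|^2-\psi-1\big|$ over the rectangle has a positive absolute lower bound.

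Let $J$ be a large integer. Since $\mathscr D$ contains no disk of radius $3$, there is $t_0$ with $0\le H-h-5J-t_0\le6$ and $X(t_0)\le3$. Each point of $\mathscr D_{t_0}$ is within distance $2$ of $\mathscr S$, so Theorem A.3(i) gives $P\le Ct_0^{-1/2}$ there. By (3.4), $|\mathscr D_{t_0}|\le C(h+J)$.

Take $M$ large in terms of $h$ and $J$, and then $g$ small. Then (3.3) gives $\int_{\mathscr D_{t_0}}|P|\le C$, with $C$ independent of $J$. If the conclusion failed, $\mathscr D_{t_0}$ would contain $J$ disjoint rectangles as above. This is impossible for large $J$. ∎

### 5.3. Counting disks

Fix $M$. By Lemma 5.1, there is $\mu\in(0,r_0]$ such that, on $\mathscr W_M$,
$$g\le\mu,\quad t\le H,\quad X(t)\le\mu\qquad\Longrightarrow\qquad\operatorname{dist}(H-t,4\mathbb Z)<\tfrac1{10}.$$
Choose $\delta\in(0,\mu]$ so that Lemma 5.3 applies when $g\le\delta$, and so that its constant satisfies $C_M\delta<\mu$.

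Consider a wave in $\mathscr W_M$ with $g\le\delta d$. Call a height $t\le H$ *thin* if $X(t)\le\mu d$, and assign to it the integer nearest $(H-t)/4$. The crest is thin. Let $k\ge0$ be the largest integer that is assigned.

**Lemma 5.5** (Disk number). *On $\mathscr W_M\cap\{g\le\delta d\}$, the following hold.*

(a) *$k$ is locally constant.*

(b) *$4k\le a+\frac1{10}$.*

(c) *If $1\le t\le H$ and $X(t)\le r_0$, then $4k\ge H-t-\frac15$.*

*Proof.* Part (b) is immediate, and (c) is Lemma 5.3 with $r=r_0$.

For (a), note that the thin heights are the values $d+w(\xi)$ at points $\xi\ge0$ with $x(\xi,1)\le\mu d$. This is a closed condition, and it forces $\xi\le\mu$ by Lemma 2.2. Hence $k$ is upper semicontinuous.

Apply Lemma 5.3 with $r=\mu d$ at a height realizing $k$. We obtain a height within $\frac1{10}$ of it at which $X<\mu d$, and this height also realizes $k$. The strict inequality persists under perturbation, so $k$ is lower semicontinuous. ∎

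### 5.4. Proof of Theorem 1.1

Take $M=M(4)$ from Lemma 5.4. Choose $\Lambda_0\le\min(\delta,1/(16M))$ so small that this lemma applies when $g\le\Lambda_0$. On the ray $g=\Lambda d$, every wave with $a\le M$ belongs to $\mathscr W_M$ and has a disk number. By Lemmas 5.4 and 5.5(c), $a=M$ implies $k\ge1$.

Consider the set made up of the critical shear flow and the waves over the ray with $a\le M$ and $k=0$. By Lemma 5.5(a) and (b), it is open and closed in the set used to define $\mathscr C_\Lambda$. Therefore
$$a<M\quad\text{and}\quad k=0\qquad\text{on }\mathscr C_\Lambda.$$

Apply Proposition 4.4 to any segment of the ray that starts at the critical point. Only the first alternative in (4.2) can occur. Since $d=\Omega d_*/c_*$, this proves (a). Part (b) follows from Lemma 4.2.

If $c_*\to\infty$, then $d\to0$, and by Lemma 5.2 each subsequence has a further subsequence whose surfaces converge to some $\mathscr T(\nu,0)$ with $\nu\ge1$. If $\nu\ge2$, there are heights $t_n\to4$ with $X_n(t_n)\to0$. Lemma 5.5(c) then gives $k\ge1$, a contradiction. Hence $\nu=1$, which proves (c). ∎

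## 6. Towers

### 6.1. Flatness of the base

The quantity $a-4k$ is approximately the amplitude of the base on which the disks stand. We show that a base of small amplitude is asymptotically flat.

**Lemma 6.1.** *For each $M$ there is $\beta_0>0$ with the following property. Consider a sequence in $\mathscr W_M$ with $d_n\to d\in(0,1)$, $g_n\to0$, and fixed disk number $k$. Suppose that either*

(i) *$\limsup(a_n-4k)\le(1-d)/2$, or*

(ii) *$d\le\frac12$ and $\partial_\zeta f_n(0)\le(1+\beta_0)d_n$.*

*Then $\int w_n\to0$ and $\mathscr S_n\to\mathscr T(k,d)$.*

*Proof.* We first show that
$$\int\Big((d_n+g_n)w_n^2+\tfrac13w_n^3\Big)\le(1-d)\int w_n+o(1).\tag{6.1}$$

In case (i), Lemma 5.3 gives heights $t_n=d_n+w_n(\xi_n)$ that realize $k$ and satisfy $X_n(t_n)\to0$. Then $\xi_n\to0$ by Lemma 2.2, and $H_n-t_n\to4k$ by Lemma 5.1. Thus $w_n\le(1-d)/2+o(1)$ outside an interval whose length tends to zero, and (6.1) follows.

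In case (ii), we have $\mathcal Ew_n(0)\le\beta_0d_n$, so $w_n\le C\beta_0$ for $|\xi|\ge1$. Moreover, (2.4) gives
$$\int_{-1}^1\varphi_2(w_n)\le C\,\mathcal E\varphi_2(w_n)(0)\le C_M\frac{\mathcal Ew_n(0)^2}{d_n}\le C_M\beta_0\int w_n.$$
So (6.1) holds if $\beta_0$ is small.

Insert (6.1) into (2.6), and use $\varepsilon_n\to1-d$ together with Lemma 3.6. This gives $\int w_n\to0$, and hence $w_n\to0$ pointwise on $(0,\infty)$. Lemma 3.4 with $\xi_0=0$ and a diagonal argument produce heights $t_n'\to d$ with $X_n(t_n')\to0$. These heights are thin and asymptotically the lowest possible, so they realize $k$. Lemma 5.1 completes the proof. ∎

### 6.2. Proof of Theorem 1.2

Take $M=M(4N+4)$ from Lemma 5.4, and put $\theta:=(1-d_0)/4$. By Lemma 5.2, we can choose $d_1<\min(d_0,\frac18)$ so that each wave in $\mathscr W_M$ with $d\le d_1$ has an integer $\nu\ge1$ with
$$|a-4\nu|\le\theta,$$
and so that, when $\nu\ge2$, it has $X(t)\le r_0$ at some $t$ within $\frac1{10}$ of $4$. The integer $\nu$ is locally constant on $\{d\le d_1\}$.

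Now let $gd=F^{-2}$ with $F$ large. The disk number is defined whenever $d\ge d_1/2$. By Lemma 5.5(b) and (c),
$$\nu-1\le k\le\nu\qquad\text{when }d=d_1.\tag{6.2}$$

As $F\to\infty$, we have $g\to0$ uniformly over the waves in $\mathscr W_M$ with Froude number $F$. Otherwise $d\to0$ along a sequence on which $g$ is bounded below, contrary to Lemma 5.2.

Apply Proposition 4.4 to the arc of $\{gd=F^{-2}\}$ from its critical point to $g=1$. For large $F$, only the alternative $a=M$ is possible. We obtain a path in $\mathscr K_F\cap\mathscr W_M$, parameterized by $s\in[0,1]$, with the following endpoints:

- At $s=0$, we have $d>d_1$ and $k=0$.
- At $s=1$, we have $a=M$. Thus $\nu\ge N+1$ if $d\le d_1$, and $k\ge N+1$ if $d\ge d_1$, by Lemmas 5.4 and 5.5(c).

Since $k$ is constant on any interval where $d\ge d_1$, the path must reach $d=d_1$. The first time it does so, $\nu=1$ by (6.2). Let $s_1<1$ be the last time at which $d\le d_1$ and $\nu\le N$. Because $\nu$ is locally constant, $d(s_1)=d_1$ and $d>d_1$ immediately after $s_1$.

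As $k(s_1)\le N$, the path must return to $d=d_1$, say first at $s_2>s_1$. There $\nu\ge N+1$, so $k(s_2)\ge N$. It follows that $k=N$ on $[s_1,s_2]$ and that $\nu(s_1)=N$.

Hence $a-4N\le\theta$ at $s_1$, while $a-4N\ge3$ at $s_2$. Let $s_3\in(s_1,s_2)$ be the first time at which $a-4N=2\theta$. We claim that $d(s_3)>d_0$ for large $F$. Otherwise, along a sequence $F\to\infty$, the waves at $s_3$ would satisfy hypothesis (i) of Lemma 6.1. That lemma would give $a-4N\to0$, a contradiction.

There is therefore a time in $(s_1,s_3)$ at which $d=d_0$, $k=N$ and $a-4N\le(1-d_0)/2$. By Lemma 6.1, the surfaces of these waves converge to $\mathscr T(N,d_0)$. ∎

### 6.3. Proof of Theorem 1.3

The ratio $\ell:=f_\zeta(0)/d\ge1$ measures the width of the foot of the wave in units of the depth. A foot that is wide on this scale, but bounded as $d\to0$, exerts a large upward force.

**Lemma 6.2** (Force at the foot). *For a sequence in $\mathscr W_M$ with $d_n\to0$ and $\ell_n\to\ell<\infty$, we have*
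$$\sqrt\ell-1\le C_M\liminf g_n/d_n.$$

*Proof.* Since $\mathcal E(w_n/d_n)(0)$ is bounded, so is $\int_{-1}^1w_n/d_n$. By monotonicity, $w_n/d_n$ is uniformly bounded outside each neighborhood of the origin. Thus $w_n^2/d_n$ and $\varphi_2(w_n)/d_n$ have bounded integrals over $[-1,1]$, and tend to zero uniformly away from the origin.

Write $S:=\operatorname{sech}(\pi\zeta/2)$. Along a subsequence realizing the lower limit, and locally uniformly in $\Pi$,
$$\frac{\mathcal E(w_n^2/2)}{d_n}\to\kappa_1S^2,\qquad\frac{\mathcal E\varphi_2(w_n)}{d_n}\to\kappa_2S^2,\qquad\frac{\partial_\zeta f_n}{d_n}\to\Phi,\qquad V_n\to V,$$
with constants $\kappa_1,\kappa_2\ge0$. On $\partial\Pi$ we have $|V_n|\le1+d_n+w_n$, so $|V|\le1$. From (2.3) we get $V\Phi=1-\kappa_1S^2$, and then
$$(1-V)^2\Phi=\kappa_2S^2,\qquad(1+V)^2\Phi=4+(\kappa_2-4\kappa_1)S^2.$$

The last expression is not identically zero, so $V$ omits the value $-1$ by the maximum modulus principle. Since $S^2$ takes every positive value in $\Pi$, it follows that $\kappa_2\ge4\kappa_1$. On $\mathbb R$ we thus have
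$$(1-V)\sqrt\Phi=\sqrt{\kappa_2}\,S,\qquad2\le(1+V)\sqrt\Phi\le2+\sqrt{\kappa_2}\,S.$$
In particular, $\sqrt\ell\le1+\sqrt{\kappa_2}$.

Because $V(0)>-1$ and $V_n$ increases on $(0,\infty)$, the integrand in (2.5) is nonnegative for large $n$. Fatou's lemma gives
$$\liminf\frac{2g_nA_n}{d_n}\ge\int(1-V^2)\Phi\ge2\sqrt{\kappa_2}\int S=4\sqrt{\kappa_2}\ge4(\sqrt\ell-1).$$
Finally, $A_n\le C_M$ by Lemma 3.6. ∎

*Proof of Theorem 1.3.* We use the path from Section 6.2 with $N=1$ and $d_0=\frac12$, which fixes $M$ and $\beta_0$. By Lemma 6.2, we can choose $\ell_0>1+\beta_0$ large, and then $d_1$ small, so that waves in $\mathscr W_M$ with $d\le d_1$ satisfy
$$\ell=\ell_0\ \Longrightarrow\ g/d>\Lambda,\qquad\qquad1+\beta_0\le\ell\le\ell_0\ \Longrightarrow\ g/d\ge1/C_M.\tag{6.3}$$

Let $s''$ be the first time at which $d=d_1$ and $k\ge1$. At all earlier times with $d\ge d_1$, we have $k=0$. Since $k$ is locally constant, there is a last such time $s'<s''$. On $[s',s'']$ we have $d\le d_1$, and so $\nu=1$ by (6.2). It follows that $k(s'')=1$.

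Let $F\to\infty$. At $s''$ we have $a-4\le\theta$, so Lemma 6.1(i) gives $\ell(s'')\to1$. At $s'$ we have $k=0$ and $a\ge1$, so Lemma 6.1(ii) forces $\ell(s')>1+\beta_0$. Since $g/d=(Fd_1)^{-2}\to0$ there, (6.3) improves this to $\ell(s')>\ell_0$.

Hence $\ell=\ell_0$ at some time in $(s',s'')$, and at that time $g/d>\Lambda$. By continuity, some wave in this interval has $g/d=\Lambda$. It satisfies $d=(F\sqrt\Lambda)^{-1}\to0$ and $\nu=1$, so its surface converges to $\mathscr T(1,0)$ by Lemma 5.2. ∎

## Appendix A. Quoted results

Part (i) of the first theorem is standard; see the proof of [4, Theorem 2.1]. Part (ii) is the small-amplitude theorem of Haziot and Wheeler [13]. Their parameters are $\gamma=d$ and $\alpha=gd$, and their system reduces to (2.2) after rescaling and solving the kinematic condition.

**Theorem A.1.**

(i) *If $\sigma<1$, then $G-\sigma\colon\mathscr X\to\mathscr Y$ is an isomorphism.*

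(ii) *Fix $d\in(0,1)$. There is a neighborhood of $0$ in $\mathscr X$ that contains exactly one wave for each sufficiently small $\varepsilon>0$. This wave tends to $0$ as $\varepsilon\to0$, and $\mathscr F_w$ is invertible at it.*

We use Smale's degree modulo $2$ [21] in the following form. It applies because Fredholm maps are locally proper.

**Theorem A.2.** *Let $J$ be an interval and let $\mathscr G\colon\mathscr X\times J\to\mathscr Y$ be smooth. Let $K$ be a relatively open subset of $\mathscr G^{-1}(0)$ that is compact over compact subintervals of $J$, and on which $\mathscr G_w$ is Fredholm of index zero. Then each slice $K_t$ has a degree in $\mathbb Z/2\mathbb Z$, which is determined by $K_t$ and $\mathscr G(\cdot,t)$ and is independent of $t$. It is $0$ if $K_t$ is empty, and $1$ if $K_t$ is a single point at which $\mathscr G_w$ is invertible.*

Finally, we recall Beurling's estimate [11] and Wolff's length–area lemma [19].

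**Theorem A.3.**

(i) *Let $D\subset\mathbb C$ be open, $z\in D$, and $0<\varrho<r$. Suppose that a continuum in the complement of $D$ meets both $\overline{B_\varrho(z)}$ and $\partial B_r(z)$. Then the harmonic measure of $\partial B_r(z)$ at $z$, relative to $D\cap B_r(z)$, is at most $C(\varrho/r)^{1/2}$.*

(ii) *Let $f$ be conformal and injective on a half-disk of radius $1$, with image of area $A_0$. For $0<r<1$, some concentric semicircle with radius in $(r,\sqrt r)$ has an image of length at most $C(A_0/|\log r|)^{1/2}$.*
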